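# Stability of solitary waves and fronts of arbitrary amplitude in Fermi–Pasta–Ulam chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study supersonic travelling waves in FPU chains whose potential is strictly convex on the range of the wave. A solitary wave with strain of one sign is asymptotically stable in the energy space if $dH/dc>0$, and spectrally unstable if $dH/dc<0$. The variational waves of Friesecke and Wattis always satisfy $dH/dc>0$, so they are all stable. Every monotone front is asymptotically stable as well. No smallness, largeness or integrability is assumed. The main step is to show that, in the stable cases, all Floquet multipliers are real.

## 1. Introduction

### 1.1 Previous results

The existence of travelling waves in the chain
$$\ddot q_j=\Phi'(q_{j+1}-q_j)-\Phi'(q_j-q_{j-1})$$
is known without any small parameter. Friesecke and Wattis [FW] treat potentials that are superquadratic on a half-line. By minimizing kinetic energy at fixed potential energy, they obtain supersonic solitary waves with strain in that half-line. Herrmann and Rademacher [HR] obtain monotone supersonic fronts for convex $\Phi$ by minimizing an action. Herrmann [He] extends the existence of fronts to nonconvex $\Phi$.

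Stability is harder. The lattice has no continuous translation symmetry, so the usual energy–momentum method is unavailable. Friesecke and Pego [FP] reduced nonlinear stability to a spectral condition in exponentially weighted spaces, and Mizumachi [Mi] extended their theory to the energy space. The spectral condition has been verified for:

- waves near the KdV limit [FP];
- solitons of the integrable Toda lattice [MP];
- waves of sufficiently high energy in a class of singular potentials [HM].

Herrmann and Matthies [HM] state that the problem remains open at moderate speeds. It is known that a critical point of the energy $H(c)$ produces a change of stability [CKVX]. That local analysis does not exclude other unstable multipliers. For fronts I know only numerical evidence of stability; see [HR].

### 1.2 Results

Put $u_{2j}=-\dot q_j$, $u_{2j+1}=q_{j+1}-q_j$, $\Phi_0(s)=s^2/2$ and $\Phi_1=\Phi$. Subscripts of potentials and profiles are read modulo 2. The chain becomes
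$$\dot u_n=\Phi'_{n-1}(u_{n-1})-\Phi'_{n+1}(u_{n+1}).\tag{1}$$
A travelling wave of speed $c>0$ is a solution $u_n=P_n(n/2-ct)$ whose profile $P=(P_0,P_1)=(V,R)$ has finite limits $P^\pm$ at $\pm\infty$. We always assume:

**(H)** $\Phi$ is $C^3$ and $\Phi''>0$ near the closure of the range of $R$. The wave is supersonic: $\gamma:=\max_\pm\sqrt{\Phi''(R(\pm\infty))}/c<1$.

The wave is a *monotone front* if $R$ is monotone and nonconstant. It is a *solitary wave* if $P^\pm=0$ and $R\not\equiv0$ does not change sign. In the second case we normalize $\Phi(0)=\Phi'(0)=0$, and the energy is $H=\sum_n\Phi_n(u_n)$.

Let $\|\cdot\|$ be the $\ell^2$ norm and set
$$\|b\|_\xi=\|(e^{\alpha(n-2\xi)}b_n)_n\|,\qquad \alpha>0,\quad \gamma\sinh\alpha<\alpha .$$
Let $\ell^2_\alpha$ be the space with norm $\|\cdot\|_0$. The *monodromy* $M$ is the linearized flow over time $1/c$, followed by the shift $(Sb)_n=b_{n+2}$. On $\ell^2_\alpha$, its spectrum outside the disc of radius
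$$r_\alpha=e^{-2(\alpha-\gamma\sinh\alpha)}<1$$
consists of isolated eigenvalues of finite multiplicity (Lemma 5). We call these the *multipliers*.

Write $p(\xi,c)=(P^c_n(n/2-\xi))_n$. Here $P^c$ is the family in Theorem 1(a); for a front the speed is fixed. We call a wave *asymptotically stable* if, for every sufficiently small $\alpha$, there are $C,\beta,\delta_0>0$ with the following two properties.

1. If $\delta=\|u(0)-p(0,c)\|\le\delta_0$, then $u$ exists for all $t\ge0$. There are $c_\infty$ with $|c_\infty-c|\le C\delta$ and a piecewise linear $\xi(t)$ with $\dot\xi\to c_\infty$ such that, for every $N$,
$$\sup_{t\ge0}\|u(t)-p(\xi(t),c_\infty)\|\le C\delta,\qquad \|u(t)-p(\xi(t),c_\infty)\|_{\ell^2(n\ge2\xi(t)-N)}\to0 .$$
2. If also $\delta'=\|u(0)-p(0,c)\|_0\le\delta_0$, then for some $\xi_\infty$,
$$\|u(t)-p(\xi_\infty+c_\infty t,c_\infty)\|_{c_\infty t}\le C\delta' e^{-\beta t}.$$

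**Theorem 1.** *Consider a solitary wave satisfying (H).*

*(a) After a translation, $R$ is even and strictly monotone on $(0,\infty)$. The wave lies on a locally unique $C^2$ curve $c\mapsto P^c$ of even solitary waves. Denote their energy by $H(c)$.*

*(b) If $H'(c)>0$, all multipliers lie in $(0,1]$, the multiplier $1$ has algebraic multiplicity two, and the wave is asymptotically stable.*

*(c) If $H'(c)<0$, there is a real multiplier larger than $1$.*

*(d) Suppose that $W=V/c$ locally minimizes $\int W^2$ among profiles of the same sign with the same value of $\int\Phi\big(\int_{x-1/2}^{x+1/2}W\big)dx$. Then $H'(c)>0$.*

Thus every Friesecke–Wattis wave satisfying (H) is asymptotically stable. This includes their waves in the cubic, quartic and Lennard-Jones chains, at every energy.

**Theorem 2.** *Every monotone front satisfying (H) is asymptotically stable, with $c_\infty=c$. Its multipliers lie in $(0,1]$, and the multiplier $1$ is algebraically simple.*

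This covers all fronts of [HR] for $C^3$ potentials with $\Phi''>0$. We do not treat $H'(c)=0$, the degenerate case $\Phi''(0)=0$, or waves that enter a nonconvex part of $\Phi$.

### 1.3 Method

The linearized profile equation defines a self-adjoint operator $K$. We prove that $\|K\|\le1$ forces the multipliers of the non-self-adjoint operator $M$ to be real and at most $1$. This handles fronts. The proof uses a star–triangle relation of the type studied in [LP], in a reduction resembling core chasing [AMRVW].

For a solitary wave $\|K\|>1$. We remove the two neutral modes by a Darboux–Moutard type transformation that exists for every $\Phi$. The new operator satisfies $\|\tilde K\|<1$ when $H'>0$. The transformation plays the role of the linearized Bäcklund map of [MP]. Dividing by the wave itself was suggested by the treatment of the dual gKdV equation in [MM].

The passage to nonlinear stability follows ideas of [FP] and [Mi]. We prove it in full, since fronts are not covered there.

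Replacing $(\Phi,V,t)$ by $(\Phi/c^2,V/c,ct)$, we assume from now on that the given wave has speed $1$.

## 2. Linear systems with travelling coefficients

A *coefficient* is a pair $a=(a_0,a_1)$ of positive continuous functions on $\mathbb R$, with positive finite limits at $\pm\infty$ and
$$\gamma^2:=\max_\pm(a_0a_1)(\pm\infty)<1.$$
Define $\kappa>0$ by $\gamma\sinh(\kappa/2)=\kappa/2$. The condition on $\alpha$ is then $0<2\alpha<\kappa$.

We identify a pair $f$ with the lattice function $f_n=f_{n\bmod2}(x)$, where $x=n/2-t$. Such lattice functions are called *stationary*. With $(Df)_n=f_{n-1}-f_{n+1}$, consider
$$\dot b=D(ab).\tag{2}$$
Let $\mathcal U_a$ be its propagator and put $M_a=S\,\mathcal U_a(1,0)$. The linearization of (1) about a wave has $a=(1,\Phi''(R))$.

The adjoint equation is $\dot\phi=aD\phi$. For solutions $b$ and $\phi$ of the two equations,
$$\tfrac{d}{dt}(\phi_nb_n)=J_{n-1}-J_n,\qquad J_n=a_nb_n\phi_{n+1}+a_{n+1}b_{n+1}\phi_n.\tag{3}$$
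We write $\langle\phi,b\rangle=\sum_n\phi_nb_n$.

Let $(Af)(x)=\int_{x-1/2}^{x+1/2}f$. A pair $f$ is a stationary solution of (2) exactly when, for some constants $C_i$,
$$f_i=A(a_{1-i}f_{1-i})+C_i,\qquad i=0,1.\tag{4}$$
If $f\to0$ at $+\infty$, then $C_i=0$ and $f_1=Kf_1$, where
$$K=K_a=Aa_0Aa_1 .$$

The operator $K$ is self-adjoint and nonnegative on $L^2(\mu)$, where $d\mu=a_1dx$. Its kernel $k(x,y)$ with respect to $\mu$ is continuous, positive for $|x-y|<1$, and zero otherwise. For each $\varepsilon>0$, outside a compact set,
$$\sqrt{a_1(x)a_1(y)}\,k(x,y)\le(\gamma^2+\varepsilon)(1-|x-y|)_+ .$$
So the essential spectrum of $K$ lies in $[0,\gamma^2]$. Put $\rho=\|K\|$. If $\rho\ge1$, then by the Perron–Frobenius theorem $\rho$ is a simple eigenvalue with a positive eigenfunction $\omega$.

If $v>0$ and $Kv=v$, expanding the square gives, for all real $f\in L^2$,
$$\langle f,(1-K)f\rangle=\frac12\iint k(x,y)v(x)v(y)\Big(\frac fv(x)-\frac fv(y)\Big)^2d\mu\,d\mu.\tag{5}$$
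This does not require $v\in L^2$.

The central result is the following.

**Theorem 3.** *If $\rho\le1$, every multiplier of $M_a$ lies in $(0,1]$.*

We prove it in Section 3, after three preliminary lemmas.

**Lemma 4.** *Let $f\ge0$ be continuous and $O(e^{2\alpha|x|})$. Suppose that for each $\gamma_1>\gamma$ we have $f\le\gamma_1^2A^2f$ outside a compact set. Then $f=O(e^{-\kappa'|x|})$ for every $\kappa'<\kappa$. Consequently $\ker(M_a-1)\cong\ker(K-1)$.*

*Proof.* Take $2\alpha<\kappa'<\kappa$ and $\gamma_1$ close to $\gamma$. Then $\gamma_1^2A^2$ multiplies $e^{\pm\kappa'x}$ by a number less than $1$. Iterating $f\le\gamma_1^2A^2f+C\mathbf 1_{[-L,L]}$ gives the decay.

A fixed vector of $M_a$ generates a stationary solution $f=O(e^{-2\alpha x})$. Hence $f_1=Kf_1$, and the decay estimate applies to $|f_1|$. Conversely, an element of $\ker(K-1)$ is bounded, so it decays at every rate $\kappa'<\kappa$. It therefore yields a fixed vector in $\ell^2_\alpha$. ∎

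In the next lemma we also use (2) with cut-off coefficients $\theta a$.

**Lemma 5.** *Given $r>r_\alpha$, there are a coefficient $\bar a$, an equivalent norm on $\ell^2_\alpha$, and $\varepsilon>0$ such that $\|M_{\theta\bar a}\|\le r$ for all smooth $\theta:\mathbb R\to[0,1]$ with $|\theta'|\le\varepsilon$. The operator $M_{\theta a}-M_{\theta\bar a}$ is compact. It converges in norm to $M_a-M_{\bar a}$ as $\theta\to1$ locally uniformly.*

*Proof.* Let $\log\bar a$ interpolate slowly between the two limits of $\log a$, so that $\bar a_0\bar a_1\le\gamma^2$ and $|(\log\bar a_i)'|\le\varepsilon$. For a solution with coefficient $\theta\bar a$, put $E=\sum e^{2\alpha(n-2t)}\bar a_n|b_n|^2$. Then
$$\begin{aligned}\dot E&=(-4\alpha+O(\varepsilon))E+2\sum e^{2\alpha(n-2t)}\bar a_n\bar a_{n+1}(e^{2\alpha}\theta_n-\theta_{n+1})\operatorname{Re}(\overline{b_n}b_{n+1})\\&\le(-4\alpha+4\gamma\sinh\alpha+O(\varepsilon))E.\end{aligned}$$
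This proves the bound in the norm $E^{1/2}|_{t=0}$. Next,
$$M_{\theta a}-M_{\theta\bar a}=S\int_0^1\mathcal U_{\theta\bar a}(1,t)\,D\,\theta(a-\bar a)\,\mathcal U_{\theta a}(t,0)\,dt.$$
Multiplication by $a-\bar a$ is compact. The other factors are uniformly bounded, and they converge strongly together with their adjoints. The remaining claims follow. ∎

Taking $\theta=1$ and applying the analytic Fredholm theorem justifies the definition of multipliers.

**Lemma 6.** *If $\rho=1$, then $1$ is an algebraically simple multiplier of $M_a$. Its continuation $z(s)$ as a multiplier of $M_{sa}$ satisfies $z'(1)>0$.*

*Proof.* By Lemma 4, $\ker(M_a-1)$ is spanned by a positive stationary solution $\psi$. Put $\phi_i(x)=-\int_{-\infty}^xa_i\psi_i$. Then $D\phi=\psi$ and $\dot\phi=aD\phi$. So $\phi$ defines a bounded $M_a$-invariant functional on $\ell^2_\alpha$. Telescoping gives
$$\langle\phi,\psi\rangle=-\phi_0(\infty)\phi_1(\infty)<0,$$
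which proves simplicity. First-order perturbation theory gives
$$z'(1)\langle\phi,\psi\rangle=\int_0^1\langle\phi,D(a\psi)\rangle\,dt=-\int_0^1\sum_na_n\psi_n^2\,dt<0.\qquad∎$$

## 3. The multipliers are real

### 3.1 A five-term recurrence

**Lemma 7.** *Let $g_i>0$ for $i\ge1$, and let $g_i=w_i=0$ for $i\le0$. Suppose $w_1=g_1$ and*
$$g_i(w_{i+1}-\sigma w_{i-3})=(g_{i+1}+g_{i-1})(w_i-\sigma w_{i-2}),\qquad i\ge1.\tag{6}$$
*If $\sigma\in\mathbb C\setminus(1,\infty)$, then $w_i\ne\sigma w_{i-2}$ for all $i\ge1$.*

*Proof.* **A representation by bilinear functions.** Put $\lambda=1-\sigma$. Let $x_i=0$ for $i\le0$ and $x_i=x_{i-2}+g_i$ for $i\ge1$.

On $\mathbb R^2$, let $X_i$ denote the first coordinate for odd $i$ and the second for even $i$. Let $\Lambda_i$ be the line $\{X_i=x_i\}$, and let $r_i$ be the point $\Lambda_{i-1}\cap\Lambda_i$. Define complex functions, affine in each coordinate, by $U_i=X_1X_2$ for $i\le1$ and
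$$U_{i+1}=U_i+\lambda e_i\,\frac{(X_i-x_{i-2})(X_{i+1}-x_{i+1})}{g_ig_{i+1}},\qquad e_i=U_i(r_i),\quad i\ge1.\tag{7}$$
Note that $e_1=0$, so $U_2=U_1$. We claim that
$$U_{i+1}=U_i\ \text{ on }\Lambda_{i+1}\cup\Lambda_{i-2},\qquad U_{i+1}=\sigma U_{i-1}\ \text{ on }\Lambda_{i-1}.\tag{8}$$
The first identity is immediate. In the second, both sides vanish if $i\le1$. For $i\ge2$ it suffices to check the two points $r_i$ and $r_{i-1}$. The fraction in (7) equals $-1$ at $r_i$ and $0$ at $r_{i-1}$. Hence
$$U_{i+1}(r_i)=\sigma e_i=\sigma U_{i-1}(r_i),\qquad U_{i+1}(r_{i-1})=U_i(r_{i-1})=\sigma e_{i-1}.$$

Let $\hat w_i$ be the slope of $U_i$ along $\Lambda_i$, and let $y_i$ be the mixed second derivative of $U_i$. Compare the slopes of $U_i$ on $\Lambda_i$ and $\Lambda_{i-2}$, and then on $\Lambda_{i+1}$ and $\Lambda_{i-3}$. By (8),
$$g_iy_i=\hat w_i-\sigma\hat w_{i-2},\qquad(g_{i+1}+g_{i-1})y_i=\hat w_{i+1}-\sigma\hat w_{i-3}.$$
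So $\hat w$ solves (6) with the same initial values, and $\hat w=w$. We must show that $y_i\ne0$.

**An invariant sector.** If $\lambda=0$, then $y_i=1$. Otherwise, after complex conjugation if necessary, $\vartheta=\arg\lambda\in[0,\pi)$. The sector $\Sigma=\{\zeta\ne0:0\le\arg\zeta\le\vartheta\}$ is closed under addition. Let
$$Q_i=\{X_{i-1}\ge x_{i-1},\ X_i\ge x_i\}.$$
We prove by induction on $i\ge2$ that $e_i\ne0$ and that, on $Q_i$:

(i) $U_{i-1}/e_i$ and $U_i/e_i$ lie in $\Sigma$, and $\arg(U_{i-1}/e_i)\le\arg(U_i/e_i)$;

(ii) for $j=i-1$ and $j=i$, the function $\arg(U_j/e_i)$ is nondecreasing in $X_j$.

For $i=2$ all these quotients are positive. Assume the statement for $i$, and measure all arguments from the direction of $e_i$.

On $Q_{i+1}\subset Q_i$ the fraction in (7) is nonnegative, so $\arg U_i\le\arg U_{i+1}\le\vartheta$. Any point of $Q_{i+1}$ is reached from $r_{i+1}$ by moving first along $\Lambda_i$, where $U_i=U_{i-1}$, and then in the $X_i$ direction. By (ii),
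$$\arg U_i\ge\arg U_i(r_{i+1})=\arg e_{i+1}\ge0\quad\text{on }Q_{i+1}.$$
This proves $e_{i+1}\ne0$ and (i) for $i+1$.

It remains to show that $\arg U_{i+1}$ is nondecreasing in $X_{i+1}$. Fix a value $X_i\ge x_i$. Let $o\in\Lambda_{i-1}$ and $o'\in\Lambda_{i+1}$ be the points with this coordinate, and put $B=U_{i-1}(o)$ and $B'=U_i(o')$. By the induction hypothesis,
$$0\le\arg B\le\arg U_{i-1}(o')\le\arg B'\le\vartheta .$$
By (8), $U_{i+1}(o)=\sigma B$ and $U_{i+1}(o')=B'$. Moreover,
$$\operatorname{Im}(\overline{\sigma B}\,B')=\operatorname{Im}(\overline BB')+\operatorname{Im}(\overline{B'}\lambda B)\ge0.$$
For an affine function $f$ of a real variable, $\operatorname{Im}(\bar ff')$ is the constant $\operatorname{Im}(\overline{f(t_1)}f(t_2))/(t_2-t_1)$. So (ii) holds for $i+1$.

Letting both coordinates tend to infinity in (i) gives $y_i/e_i\in\Sigma\cup\{0\}$. Therefore $y_{i+1}=y_i+\lambda e_i/(g_ig_{i+1})\ne0$ for $i\ge2$. Also $y_1=y_2=1$. ∎

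### 3.2 Products of kicks

For $s\ge0$, the *kick* $T_n(s)$ adds $sb_n$ to $b_{n+1}$ and subtracts $sb_n$ from $b_{n-1}$. Kicks whose indices differ by at least 2 commute. A *word* $\mathsf W$ is a finite list of kicks in time order. We use the same letter for their composition.

Call $\mathsf W$ *subcritical* if there is a real sequence $\psi$ such that:

- $\psi_n=1$ for all large $n$, and $S\mathsf W\psi=\psi$;
- when the word is applied to $\psi$, each kick $T_n(s)$ with $s>0$ finds a positive $n$th entry.

**Proposition 8.** *Let $\mathsf W$ be subcritical. If $b\ne0$ vanishes for large $n$ and $S\mathsf Wb=zb$, then $0<z<1$.*

*Proof.* **Positivity.** The *potential* of $b$ is $w_n=b_{n+1}+b_{n+3}+\cdots$, so that $b=Dw$. The kick $T_n(s)$ adds $sb_n$ to $w_n$ and changes no other entry of $w$.

Repeat the word periodically in both time directions, raising all indices by 2 in each new period. Along the orbit of $\psi$, the state one period later is the present state translated by 2. The potential $\phi$ of $\psi-1$ is nondecreasing in time. Also $\psi_n-1=\phi_{n-1}-\phi_{n+1}$ equals the increase of $\phi_{n-1}$ over the preceding period. Hence *all entries along this orbit are at least $1$ at every stage.*

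**The star–triangle move.** Interchanging adjacent commuting kicks preserves subcriticality, and so does merging adjacent kicks with equal index. Now consider consecutive kicks
$$T_n(s),\ T_{n+1}(s'),\ T_n(s''),\qquad s,s'>0,\quad s''\ge0.$$
They map $(p,q)=(b_n,b_{n+1})$ to
$$p'=(1-ss')p-s'q,\qquad q'=\Delta p+(1-s's'')q,\qquad\Delta=s+s''(1-ss').$$
On the orbit of $\psi$, the numbers $p,q,p',q'$ are positive. So $ss'<1$ and $\Delta>0$. The kicks
$$T_{n+1}(s's''/\Delta),\ T_n(\Delta),\ T_{n+1}(ss'/\Delta)$$
give the same map on $(p,q)$. Both triples preserve $b_{n-1}+b_{n+1}$ and $b_n+b_{n+2}$, so they are the same operator. The new kicks find the positive entries $q$, $p'+ss'q'/\Delta$ and $q'$. The new word is therefore subcritical.

**Reduction to three sweeps.** A *sweep* applies kicks $T_n(s_n)$ in decreasing order of $n$, with only finitely many $s_n\ne0$. Suppose that a nontrivial kick of index $n$ is followed by a sweep.

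- If $s_{n+1}=0$, the kick merges into the sweep.
- Otherwise, commutations and one star–triangle move give a new sweep followed by a kick of index $n+1$.

Write the word as $Y,C_1,C_2,C_3$, where initially $Y=\mathsf W$ and the $C_j$ are trivial sweeps. Pass the kicks of $Y$ through all three sweeps, the last kick first. The surviving kicks have their indices raised by 3.

Now move the survivors to the beginning of the period. Since $ST_nS^{-1}=T_{n-2}$, this lowers their indices by 2. It conjugates $S\mathsf W$ by a product of kicks, and it preserves subcriticality.

Each such round raises the index of every survivor by 1. The largest index of a nontrivial kick never increases. So after finitely many rounds $Y$ is empty, and we may assume that $\mathsf W$ consists of three sweeps.

**The recurrence.** In the periodic extension, let $s^{(j)}_n$ be the parameters of sweep $j$, and let $w^{(j)}$ be the potential of the orbit of $b$ after that sweep. Then
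$$w_n^{(j)}-w_n^{(j-1)}=s_n^{(j)}\big(w_{n-1}^{(j-1)}-w_{n+1}^{(j)}\big),\qquad s^{(j+3)}_{n+2}=s^{(j)}_n,\qquad w^{(j+3)}_{n+2}=zw^{(j)}_n.$$
Kicks are invertible, so $z\ne0$. Put $\sigma=1/z$ and $i=2j-3n$. We may write $s_n^{(j)}=s_i$ and $w_n^{(j)}=z^{j-n}w_i$. This gives
$$w_i-\sigma w_{i-2}=s_i(w_{i+1}-\sigma w_{i-3}),\tag{9}$$
with $w_i=0$ for $i\ll0$. In the same way, the increments $m_i\ge0$ of $\phi$ satisfy
$$m_i=s_i(1+m_{i+1}+m_{i-1}).$$

Shift the index and normalize so that the first nonzero $w_i$ is $w_1=1$. Then $s_1>0$. Let $N$ be the first index larger than $1$ with $s_N=0$. Define $g_0=0$, $g_1=1$ and
$$g_{i+1}=g_i/s_i-g_{i-1},\qquad1\le i<N.$$
Since $1/s_i>(m_{i+1}+m_{i-1})/m_i$, induction gives $g_{i+1}/g_i>m_{i+1}/m_i\ge0$. Extend $g$ by positive numbers beyond $N$.

For $1\le i<N$, equation (9) is (6). For $i=N$ it says $w_N=\sigma w_{N-2}$. Lemma 7 gives $\sigma>1$. ∎

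### 3.3 Proof of Theorem 3

Fix $r>r_\alpha$. Take $\theta$ as in Lemma 5, with compact support and $\max\theta<1$. The operators $(\theta a_i)^{1/2}A(\theta a_{1-i})^{1/2}$ on $L^2(\mathbb R)$ have norm at most $\rho^{1/2}\max\theta<1$. So a Neumann series solves
$$\psi_i=1+A(\theta a_{1-i}\psi_{1-i}).$$
By (4), $\psi$ is a stationary solution for the coefficient $\theta a$. It is at least $1$, and it equals $1$ outside a compact set.

Divide $[0,1]$ into $m$ equal intervals $I_l$. For each interval use one sweep. Choose its parameters successively so that, along the orbit of $\psi(0)$, the kick of index $n$ transfers the amount $\int_{I_l}(\theta a\psi)_n\,dt$.

After sweep $l$ the state is exactly $\psi(l/m)$. Within that sweep it differs from this by $O(1/m)$. So for large $m$ the word $\mathsf W$ is well defined and subcritical. Its parameters are $\int_{I_l}(\theta a)_n\,dt+O(m^{-2})$, and they vanish outside a fixed finite set of indices. Hence $S\mathsf W\to M_{\theta a}$ in norm as $m\to\infty$.

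An eigenvector of $S\mathsf W$ satisfies $b_{n+2}=zb_n$ for large $n$. If it lies in $\ell^2_\alpha$ and $|z|>r>e^{-2\alpha}$, it must vanish there. By Proposition 8, $S\mathsf W$ has no eigenvalue in the open set
$$\Omega=\{|z|>r\}\setminus(0,1].$$

Let $\theta\to1$, and let $m\to\infty$ sufficiently fast. By Lemma 5 we obtain operators $E_j+N_j$ without eigenvalues in $\Omega$, where:

- $\|E_j\|\le r$ and $E_j\to M_{\bar a}$ strongly;
- $N_j$ is compact and $N_j\to M_a-M_{\bar a}$ in norm.

The analytic families $F_j(z)=1-(z-E_j)^{-1}N_j$ are invertible on $\Omega$. They converge in norm, locally uniformly, to
$$F(z)=(z-M_{\bar a})^{-1}(z-M_a).$$
Multipliers are isolated, so $F$ is invertible on a small circle about any $z_0\in\Omega$. For large $j$, the inverses $F_j^{-1}$ are uniformly bounded on that circle. By the maximum principle they are uniformly bounded at $z_0$. Hence $F(z_0)$ is invertible. ∎

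**The spectral part of Theorem 2.** For a monotone front, $\psi=-P'$ is a stationary solution of (2). It tends to zero at infinity by (1). So $KR'=R'$. Since $R'$ has one sign, it has no zeros, and by Lemma 4 it decays exponentially. Identity (5) gives $\rho=1$. Theorem 3 and Lemma 6 now give the assertions about multipliers.

## 4. Profiles of solitary waves

Suppose that $a$ is even. On odd functions restricted to $(0,\infty)$, the operator $A$ has kernel $\mathbf 1\{|x-y|<\frac12<x+y\}$. Hence $K$ acts on odd functions by a symmetric nonnegative kernel that is positive near the diagonal. We call it the *odd kernel*.

The next lemma is an oscillation theorem of Gantmacher–Krein type.

**Lemma 9.** *Let $a$ be even and $\rho\ge1$. Then $K$ preserves the cone*
$$\mathcal C=\{f\in L^2:f/\omega\text{ is nondecreasing}\}.$$
*Suppose also that $Kv=v$ for an odd continuous $v$, not necessarily in $L^2$, with no zero on $(0,\infty)$. Then $K\le1$ on $\omega^\perp$, and $\omega^\perp\cap\ker(K-1)\subset\mathbb Rv$.*

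*Proof.* Normalize $d\pi=\omega^2d\mu$ to be a probability measure. Put $\mathcal Py=K(\omega y)/(\rho\omega)$. This operator is the composition of two averages $y\mapsto\bar y=A(my)/Am$ with continuous weights $m>0$. For such an average,
$$(Am)\,\bar y'=m(x+\tfrac12)\big(y(x+\tfrac12)-\bar y\big)+m(x-\tfrac12)\big(\bar y-y(x-\tfrac12)\big).$$
So if $y$ is nondecreasing, then $\mathcal Py$ is nondecreasing and $C^1$. Moreover, $(\mathcal Py)'(x)=0$ only if $y$ is constant on $(x-1,x+1)$. In particular, a nonconstant nondecreasing eigenfunction of $\mathcal P$ has positive derivative everywhere.

Let $\nu$ be the norm of $\mathcal P$ on mean-zero functions in $L^2(\pi)$. We may assume $\rho\nu\ge1$. Then $\nu$ is an eigenvalue with a finite-dimensional eigenspace $E$. On mean-zero functions, the projection onto $E$ is $\lim_l(\mathcal P/\nu)^l$, which preserves monotonicity. Centred indicators of half-lines span a dense subspace. Hence $E$ is spanned by nondecreasing functions.

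Let $y\in E$, and let $y^*$ be the mean-zero primitive of $|y'|$. It belongs to $L^2(\pi)$, because $y$ is a difference of nondecreasing elements of $E$. Since $\mathcal P(y^*\pm y)$ are nondecreasing, so is $\mathcal Py^*-\nu y^*$. This function has mean zero and is orthogonal to $E$. Two nonconstant nondecreasing functions have positive covariance, so it must vanish.

Thus $y^*\pm y$ are nondecreasing elements of $E$. At any given point one of them has zero derivative, so one of them is zero. Hence every $y\in E$ is monotone. Since $E$ is invariant under reflection and contains no nonzero even function, it consists of odd functions. Now apply (5) to the odd kernel, with the positive solution $|v|$. ∎

Consider a solitary wave. Replacing $u$ by $-u$ and $\Phi(r)$ by $\Phi(-r)$ if necessary, assume $R\ge0$. The profile equations are
$$cR=AV,\qquad cV=A\Phi'(R).\tag{10}$$
They imply $R,V>0$. By Lemma 4, $R$ and $V$ are $O(e^{-\kappa'|x|})$ for all $\kappa'<\kappa$. Put
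$$\phi=(V,\Phi'(R)),\qquad\psi=-P'=D\phi .$$
Then $\phi$ is a positive solution of $\dot\phi=aD\phi$.

**Proof of Theorem 1(a).** We use moving planes in integral form, as in [CLO]. Let $d_s(x)=R(2s-x)-R(x)$. Then $d_s=A^2(q_sd_s)$, where $q_s>0$ is a difference quotient of $\Phi'$. On $(s,\infty)$ we write this equation with the odd kernel of $A^2$ centred at $s$.

Choose $L$ and $\gamma_1<1$ with $\Phi''\le\gamma_1^2$ on $[0,\sup_{x\ge L}R]$. If $x\ge L$ and $d_s(x)<0$, then $q_s(x)\le\gamma_1^2$. So the negative part of $d_s$ on $(s,\infty)$ satisfies
$$\sup d_s^-\le\big(\gamma_1^2+C\,|\{d_s<0\}\cap(s,L)|\big)\sup d_s^-.$$
Hence $d_s\ge0$ on $(s,\infty)$ whenever the displayed measure is small. In particular this holds for $s\ge L$.

Let $s_0$ be minimal such that it holds for all $s\ge s_0$. This number is finite because $R(-\infty)=0$. If $d_{s_0}\not\equiv0$, then $d_{s_0}>0$ on $(s_0,\infty)$. The measure is then small for all $s$ near $s_0$, which contradicts minimality. So after a translation, $R$ is even and $R'\le0$ on $(0,\infty)$. Since $R'=KR'$, the odd kernel gives $R'<0$ there.

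As $R'$ changes sign, $\rho>1$. Lemma 9 gives $\ker(K-1)=\mathbb RR'$.

For $0\le\kappa'<\kappa$, consider the even continuous functions with norm $\sup\cosh(\kappa'x)|f(x)|$. On this space,
$$K=\gamma^2A^2+A^2(a_1-\gamma^2)$$
is a strict contraction plus a compact operator. Also $1-K$ is injective there, by Lemma 4. So $1-K$ is invertible. The implicit function theorem, applied to $c^2R=A^2\Phi'(R)$, gives the $C^2$ curve. By local uniqueness, its germ does not depend on $\kappa'$.

The nearby profiles are nonnegative. Indeed, a small negative minimum $-m$ would give $c^2R^c\ge\Phi'(-m)>-c^2m$ everywhere. ∎

**Proof of Theorem 1(d).** Put $W=V^c/c$ and $\mathcal L=1-Aa_1A$, acting on $L^2(\mathbb R)$. Averaging the conserved energy over a period gives
$$H(c)=\int\big(\tfrac12c^2W^2+\Phi(AW)\big)dx.$$
Differentiate this identity and $c^2W=A\Phi'(AW)$ at $c=1$. With $W_c=\partial_cW$, we obtain
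$$H'=\langle W,W\rangle+2\langle W,W_c\rangle,\qquad\mathcal LW_c=-2W.$$
Since $W>0$, the sign constraint does not restrict small continuous variations of compact support. So the second-order condition for a minimum gives $\mathcal L\ge0$ on $W^\perp$.

Suppose $\langle W,W_c\rangle<0$. Then $L^2=W^\perp\oplus\mathbb RW_c$ is an $\mathcal L$-orthogonal decomposition, and $\langle\mathcal LW_c,W_c\rangle>0$. So $\mathcal L\ge0$, which contradicts $\|Aa_1A\|=\rho>1$. Hence $H'\ge\langle W,W\rangle>0$. ∎

**Lemma 10.** *There are positive constants $B_i,B_i',\nu,\varepsilon$ and real constants $\nu_i$ such that, as $x\to+\infty$,*
$$\begin{gathered}\phi_i=(B_i+O(e^{-\varepsilon x}))e^{-\kappa x},\qquad\psi_i=(B_i'+O(e^{-\varepsilon x}))e^{-\kappa x},\\\partial_cP_i=(-\nu x+\nu_i+O(e^{-\varepsilon x}))\,\psi_i .\end{gathered}$$

*Proof.* Write $\hat f(s)=\int fe^{sx}dx$ and $\hat A(s)=\sinh(s/2)/(s/2)$. Put $Y=\partial_cR$ and
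$$N_1=\Phi'(R)-\gamma^2R,\qquad N_2=(a_1-\gamma^2)Y.$$
Both $N_i$ decay at every rate below $2\kappa$. By (10), for $|\operatorname{Re}s|<\kappa$,
$$\hat R=\frac{\hat A^2\hat N_1}{1-\gamma^2\hat A^2},\qquad\hat Y=\frac{\hat A^2\hat N_2-2\hat R}{1-\gamma^2\hat A^2}.$$
For nonreal $s$ we have $|\hat A(s)|<\hat A(\operatorname{Re}s)$. Also $\hat A=O(|s|^{-1})$ in vertical strips. So for small $\varepsilon$, the only zero of the denominator in $0\le\operatorname{Re}s\le\kappa+\varepsilon$ is a simple zero at $\kappa$. Both quotients are $O(|s|^{-2})$. Shifting the inversion contour gives
$$R=(B+O(e^{-\varepsilon x}))e^{-\kappa x},\qquad Y=\Big(-\frac{2B\,x}{\gamma^2(\hat A^2)'(\kappa)}+\text{const}+O(e^{-\varepsilon x})\Big)e^{-\kappa x}.$$

To see that $B>0$, take $\kappa_1\in(\kappa,\kappa+\varepsilon)$ and $\gamma_1=1/\hat A(\kappa_1)<\gamma$. For large $L$, the function $d=R-\delta e^{-\kappa_1x}$ satisfies $d\ge\gamma_1^2A^2d$ on $[L,\infty)$. For small $\delta>0$ it is nonnegative on $[L-1,L]$. It therefore has no negative minimum on $[L,\infty)$, and $B>0$ follows.

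Finally, use $V=A\Phi'(R)$, $\partial_cV=A(a_1Y)-V$ and $\gamma\hat A(\kappa)=1$. The leading terms of $V$ and $\partial_cV$ are $\gamma$ times those of $R$ and $Y$. From $\psi=D\phi$ we get $\psi_i=(\kappa+O(e^{-\varepsilon x}))P_i$. The lemma follows, with the same $\nu$ for both parities. ∎

## 5. Removing the solitary wave

Define
$$\tilde a_n=a_n\,\frac{\phi_{n-1}\phi_{n+1}}{\phi_n^2}.\tag{11}$$
By Lemma 10, this is an even coefficient with the same $\gamma$. Write $\tilde M,\tilde K,\tilde\rho$ for the associated objects. A direct computation gives
$$\tfrac d{dt}(1/\phi)=\tilde a\,D(1/\phi).\tag{12}$$
For $b\in\ell^2_\alpha$, put
$$h_n=\sum_{m>n}\phi_mb_m,\qquad\tau_n=\frac{h_n}{\phi_n\phi_{n+1}},\qquad(\mathcal Tb)_n=\phi_n(\tau_{n-1}-\tau_n).$$
Thus $h_n$ is the linearized energy ahead of site $n$. For $b=\psi$ we have $\tau\equiv1$, so $\mathcal T\psi=0$.

**Proposition 11.** *The map $\mathcal T$ sends solutions of (2) to solutions of $\dot{\tilde b}=D(\tilde a\tilde b)$. Counted with algebraic multiplicity, the multipliers of $M$ are those of $\tilde M$ together with two copies of $1$.*

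*Proof.* Let $\tilde b=\mathcal Tb$. From $b_n=\phi_{n-1}\tau_{n-1}-\phi_{n+1}\tau_n$ we get
$$b_n-\psi_n\tau_n=\phi_{n-1}(\tau_{n-1}-\tau_n),\qquad b_{n+1}-\psi_{n+1}\tau_n=\phi_{n+2}(\tau_n-\tau_{n+1}).$$
By (3), $\dot h_n=J_n$. Hence
$$\begin{aligned}\dot\tau_n&=\frac{a_n}{\phi_n}(b_n-\psi_n\tau_n)+\frac{a_{n+1}}{\phi_{n+1}}(b_{n+1}-\psi_{n+1}\tau_n)\\&=\frac{\tilde a_n\tilde b_n}{\phi_{n+1}}+\frac{\tilde a_{n+1}\tilde b_{n+1}}{\phi_n}.\end{aligned}$$
It follows that
$$\dot{\tilde b}=D(\tilde a\tilde b)+\big[\dot\phi/\phi+\phi\,\tilde a\,D(1/\phi)\big]\tilde b .$$
The bracket vanishes by (12).

Now fix $t=0$, and let $\mathcal Y=\{b\in\ell^2_\alpha:\langle\phi,b\rangle=0\}$. We have $\phi_n\asymp e^{-\kappa|n|/2}$. Since $\alpha<\kappa/2$, convolution with $e^{-\kappa|n|/2}$ is bounded on $\ell^2_\alpha$.

For $b\in\mathcal Y$ we also have $h_n=-\sum_{m\le n}\phi_mb_m$. Using this formula for $n<0$ and the definition for $n\ge0$ gives
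$$|\phi_n\tau_n|\le C\sum_me^{-\kappa|n-m|/2}|b_m|.$$
So $b\mapsto\phi\tau$ is an isomorphism from $\mathcal Y$ onto $\ell^2_\alpha$. Its inverse is the formula for $b_n$ above.

The map $\phi\tau\mapsto\tilde b$ is bounded, and its kernel consists of constant $\tau$. It is also onto: summing from $\tau_0=0$ gives the same convolution bound with $\tilde b$ in place of $b$.

Thus $\mathcal T$ induces an isomorphism $\mathcal Y/\mathbb C\psi\to\ell^2_\alpha$ that conjugates $M$ to $\tilde M$. On $\mathbb C\psi$ and on $\ell^2_\alpha/\mathcal Y$, the operator $M$ acts as the identity. ∎

**Proposition 12.** *If $H'>0$, then $\tilde\rho<1$. If $H'<0$, then $\tilde\rho>1$, and $\tilde\rho$ is the only point of the spectrum of $\tilde K$ in $[1,\infty)$.*

*Proof.* In this proof $k$, $\mu$ and $\omega$ refer to $\tilde K$.

**Two solutions of the transformed profile equation.** The first is
$$v_n=D(1/\phi)_n=-\psi_n/(\phi_{n-1}\phi_{n+1}).$$
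By (12), it satisfies (4) for $\tilde a$ with $C_i=0$. The function $v_1$ is odd, positive on $(-\infty,0)$, and exponentially growing. So Lemma 9 gives
$$\tilde\rho\ge1\quad\Longrightarrow\quad\|\tilde K|_{\omega^\perp}\|<1.\tag{13}$$

For the second, differentiate the family of waves with respect to $c$. This gives the solution $\partial_cP+t\psi$ of (2). Its image $Z=\mathcal T(\partial_cP)$ is stationary.

As $x\to+\infty$, Lemma 10 and the identity $\sum_{m>n}\phi_m\psi_m=\phi_n\phi_{n+1}$ give
$$\tau_n=-\nu x+\nu'_{n\bmod2}+o(1)$$
with constants $\nu'_i$. So the ratios $Z_i/\phi_i$ have limits, and the sum of these two limits is $\nu>0$. In particular $Z\to0$, so (4) holds with $C_i=0$. That equation forces the two limits to have the same sign.

As $x\to-\infty$, the identity $\langle\phi,\partial_cP\rangle=H'$ gives $h_n=H'+o(\phi_n)$. Hence $Z=H'v+o(1)$.

Write $Z$ for $Z_1$ from now on. We have shown that $\tilde KZ=Z$, and that $Z$ is positive and square integrable near $+\infty$. Near $-\infty$, it has the sign of $H'$ and is not square integrable.

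**A sign rule.** Let $g\in L^2$ be continuous, with a strict constant sign $\varsigma$ near $-\infty$. Suppose that $f=(1-\tilde K)g$ vanishes near $-\infty$. We claim that
$$\varsigma\,H'\,\langle Z,f\rangle>0.\tag{14}$$
After changing the signs of $Z$ and $g$ as needed, we may assume that $Z,g>0$ and $f=0$ on $(-\infty,-L]$. We must then show $\langle Z,f\rangle>0$.

Choose $C$ with $Cg>Z$ on $[-L-1,-L]$. Put $\theta=\min(1,Cg/Z)$ for $x\le-L$, and $\theta=1$ elsewhere. Then $\theta Z\in L^2$. Using $\tilde KZ=Z$ and symmetrizing,
$$\begin{aligned}\langle Z,f\rangle&=\langle\theta Z,(1-\tilde K)g\rangle\\&=\frac12\iint k(x,y)\,(\theta(x)-\theta(y))\,\big(g(x)Z(y)-g(y)Z(x)\big)\,d\mu\,d\mu.\end{aligned}$$
The integrals converge absolutely, because $\tilde K|Z|=|Z|$ outside a compact set.

The integrand vanishes unless $x,y\le-L$. There it is nonnegative, since $\theta$ is a nondecreasing function of $g/Z$. Since $Z\notin L^2$, the function $\theta$ is not constant. So the integral is positive, which proves (14).

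**Conclusion.** If $\tilde\rho=1$, the choice $g=\omega$, $f=0$ contradicts (14).

If $\tilde\rho<1$, take a nonzero continuous $f\ge0$ with compact support in $\{Z>0\}$. Then $g=\sum_l\tilde K^lf$ is positive, and (14) gives $H'>0$.

If $\tilde\rho>1$, take a nonzero continuous $f\ge0$ in $\mathcal C$, supported in a right half-line on which $Z>0$. Write $f=f_\perp+m\omega$, where $f_\perp\perp\omega$ and $m>0$. By (13), the series
$$g=\sum_{l\ge0}\tilde K^lf_\perp+\frac{m}{1-\tilde\rho}\,\omega$$
converges and solves $(1-\tilde K)g=f$. By Lemma 9, $g\in\mathcal C$. Since $\langle g,\omega\rangle<0$, the function $g$ is negative near $-\infty$. Now (14) gives $H'<0$. ∎

**The spectral parts of Theorem 1(b) and (c).** If $H'>0$, then $\tilde\rho<1$. By Theorem 3 and Lemma 4, the multipliers of $\tilde M$ lie in $(0,1)$. Proposition 11 gives the spectral assertions of (b).

If $H'<0$, consider the real operators $M_{s\tilde a}$ for $0<s\le1$. They depend continuously on $s$ in norm. Since $K_{s\tilde a}=s^2\tilde K$, the number $1$ is a multiplier only at $s_*=\tilde\rho^{-1/2}<1$.

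By Theorem 3 and Lemma 6, there is exactly one multiplier in $(1,\infty)$ for $s$ slightly larger than $s_*$. Nonreal multipliers occur in conjugate pairs. So the number of multipliers in $(1,\infty)$, counted with multiplicity, remains odd up to $s=1$. Proposition 11 gives (c).

## 6. Nonlinear stability

We treat monotone fronts and solitary waves with $H'>0$ together. For fronts, all variations of the speed are omitted. Take $\alpha$ so small that $4\alpha<\kappa$ and $\gamma e^{2\alpha}<1$. Define the local norm
$$|b|_\xi=\|(e^{-\alpha|n-2\xi|}b_n)_n\|\le\|b\|_\xi .$$
By the decay estimates above and (1), the first and second derivatives of $p_n(\xi,c)$ are $O(e^{-2\alpha|n-2\xi|})$ for $c$ near $1$.

**The linear estimate.** The generalized eigenspace of $M$ at $1$ is the tangent space of the family $p$. The rest of the spectrum lies in a disc of radius less than $1$. By periodicity, we can therefore fix $T$ with the following property. For every $\xi$, each solution $b$ of the linearization about $p(\xi+t,1)$ satisfies
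$$\begin{gathered}b(T)=(\Delta\xi\,\partial_\xi p+\Delta c\,\partial_cp)(\xi+T,1)+b',\\|\Delta\xi|+|\Delta c|\le C\|b(0)\|_\xi,\qquad\|b'\|_{\xi+T}\le\tfrac14\|b(0)\|_\xi.\end{gathered}\tag{15}$$
Constants may now depend on $T$.

**Relative energy.** Put
$$\mathcal E(u|p)=\sum_n\big[\Phi_n(u_n)-\Phi_n(p_n)-\Phi_n'(p_n)(u_n-p_n)\big].$$
For small $u-p$, this is comparable to $\|u-p\|^2$. If $u$ and $p$ both solve (1), then
$$\tfrac d{dt}\mathcal E(u|p)=\sum_n\dot p_n\big[\Phi_n'(u_n)-\Phi_n'(p_n)-\Phi_n''(p_n)(u_n-p_n)\big].\tag{16}$$
Under a change of reference state,
$$\mathcal E(u|p')-\mathcal E(u|p)=\mathcal E(p|p')+\langle\Phi'(p)-\Phi'(p'),u-p\rangle.\tag{17}$$
Here and below, $\Phi'$ acts on the $n$th component as $\Phi_n'$.

**The radiation.** Split the initial perturbation as $u(0)-p(0,1)=w(0)+\eta_0$. For property 1 take $\eta_0=0$. For property 2 take $w(0)=0$. In both cases put $\delta=\|u(0)-p(0,1)\|+\|\eta_0\|_0$.

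Let $P^++w(t)$ solve (1). By (16), $w$ is global and $\|w(t)\|\le C\delta$. Let $e_n$ be the $n$th term of $\mathcal E(P^++w|P^+)$, and let $G=\Phi'(P^++w)-\Phi'(P^+)$. Then
$$\dot e_n=G_n(G_{n-1}-G_{n+1}),\qquad|G_nG_{n+1}|\le(\gamma+C\delta)(e_n+e_{n+1}).$$
The function $\Theta(s)=1+\tanh\alpha s$ satisfies $|(\log\Theta')'|\le2\alpha$. So summation by parts gives, for any Lipschitz path $\zeta$,
$$\frac d{dt}\sum_n\Theta(n-2\zeta)e_n\le-2\big(\dot\zeta-\gamma e^{2\alpha}-C\delta\big)\sum_n\Theta'(n-2\zeta)e_n.\tag{18}$$
In particular, if $\dot\zeta$ stays close to $1$, then $\int|w|_{\zeta}^2\,dt\le C\delta^2$.

**The iteration.** Starting from $(\xi_0,c_0)=(0,1)$, we construct decompositions
$$u(jT)=p(\xi_j,c_j)+w(jT)+\eta_j .$$
Put
$$d_j=\|\eta_j\|_{\xi_j},\qquad s_j=\sup_{jT\le t\le(j+1)T}|w(t)|_{\xi_j},\qquad\mathcal E_j=\mathcal E(u(jT)|p(\xi_j,c_j)).$$
Fix a small $\varepsilon$, and take $\delta\ll\varepsilon$. Assume that up to step $j$,
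$$|c_j-1|+\|u(jT)-p(\xi_j,c_j)\|+d_j\le\varepsilon.\tag{19}$$

On the next time interval, let $p(t)=p(\xi_j+c_j(t-jT),c_j)$ and $\eta=u-p-w$. By Gronwall's inequality, $u$ exists there and $\|u-p\|\le C\varepsilon$. Moreover,
$$\begin{aligned}\dot\eta={}&D\big[\Phi'(p+w+\eta)-\Phi'(p+w)\big]\\&+D\big[\Phi'(p+w)-\Phi'(p)-\Phi'(P^++w)+\Phi'(P^+)\big].\end{aligned}$$
The first bracket equals $(a+O(\varepsilon))\eta$, where $a$ belongs to the wave $p(\xi_j+t-jT,1)$. The second is $O(|p-P^+||w|)$ componentwise, so its $\|\cdot\|_{\xi_j}$ norm is at most $Cs_j$.

Hence, in the weighted norm, $\eta$ differs by at most $C(\varepsilon d_j+s_j)$ from the linear solution with data $\eta_j$. Apply (15) to that solution, and set
$$\xi_{j+1}=\xi_j+c_jT+\Delta\xi,\qquad c_{j+1}=c_j+\Delta c.$$
For small $\varepsilon$, Taylor's formula gives
$$d_{j+1}\le\tfrac12d_j+Cs_j,\qquad|\Delta\xi|+|\Delta c|\le Cd_j.\tag{20}$$
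Both $\dot p$ and the change of reference wave are exponentially localized. So (16) and (17) give
$$|\mathcal E_{j+1}-\mathcal E_j|\le C(d_j^2+s_j^2).\tag{21}$$

Let $\xi(t)$ interpolate the $\xi_j$ linearly, so that $\dot\xi=1+O(\varepsilon)$. Since $|\dot w|_\xi\le C|w|_\xi$, the number $s_j^2$ is at most a constant times $\int_{jT}^{(j+1)T}|w|^2_{\xi(t)}dt$. By (18), (20) and (21),
$$\sum_j(s_j^2+d_j^2)+\sup_j\mathcal E_j\le C\delta^2$$
over all steps constructed so far.

For a solitary wave, the conserved total energy equals
$$H(c_j)+\big\langle\Phi'(p(\xi_j,c_j)),\,u(jT)-p(\xi_j,c_j)\big\rangle+\mathcal E_j.\tag{22}$$
Since $H'(1)\ne0$, it follows that $|c_{j+1}-1|\le C\delta$. So in both cases (19) holds at step $j+1$, with $C\delta$ in place of $\varepsilon$. The construction therefore continues for all $j$.

**Convergence.** We have $d_j,s_j\to0$, and $\mathcal E_j$ converges by (21). The middle term of (22) is $O(d_j+s_j)$. Hence $c_j\to c_\infty$ and $\dot\xi\to c_\infty$. The uniform bound in property 1 follows from $\mathcal E_j\le C\delta^2$.

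On $\{n\ge2\xi(t)-N\}$, the remainder $\eta$ tends to zero in $\ell^2$, because its weighted norm does. For $w$, apply (18) with $\zeta=N'+c't$, where $\gamma e^{2\alpha}<c'<1$ is fixed and $\delta$ is small. The weighted energy is nonincreasing, and it is initially as small as we wish if $N'$ is large. Since $\xi(t)-c't\to\infty$, the radiation $w$ also tends to zero on this set. This proves property 1.

If $w=0$, then (20) gives $d_j\le2^{-j}\delta'$. So $c_j$ and $\xi_j-c_\infty jT$ converge geometrically, and property 2 follows. This completes the proofs of Theorems 1 and 2. ∎
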